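# Spin Gap in Double Chains of Interacting Fermions at Any Filling and Any Antiferromagnetic Exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two identical electron chains coupled only by an antiferromagnetic rung exchange are proved to have a spin gap that is uniform in their length. The exchange may be arbitrarily weak. The common filling and the on-site repulsion are arbitrary, and the chains need not be translation invariant. The cancellation of the two Berry phases takes the form of a positive weight for spin rotations. Together with a non-Abelian Ward identity and the finite propagation velocity, it forces the long-wavelength spin fluctuations to vanish. A general criterion, which allows gapless singlet excitations, converts this into a gap. A positive pair-binding energy at every filling follows.

## I. Introduction

Whether the spin gap of a two-leg ladder survives doping is an old question. Nagaosa and Oshikawa [1] derived the Berry phase of an incommensurate spin density wave from the chiral anomaly, and showed that it drops out for two locked chains. They concluded semiclassically that the doped double chain has a spin gap, and expected it to be stable when the doping times the hopping is small compared with the interchain exchange. Renormalization-group and numerical studies support a spin gap in wide parameter ranges [2]. The ladder with rung exchange and no rung hopping has since been realized with cold atoms [3]. These treatments either assume the nature of a strong-coupling fixed point or examine particular parameters.

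Rigorous results on mass generation have appeared only recently. Exponential decay has been proved for the classical two-dimensional O(n) models with n ≥ 3 [4,5]. The Haldane gap has been proved with computer assistance, and the method has been extended to other models at specified couplings [6]. These results do not cover a doped ladder. It is not a classical ferromagnet, and its charge mode is gapless. The finite-size criteria of Knabe type [7] also fail here, since they require a frustration-free Hamiltonian. We know of no earlier proof of the spin gap of doped repulsive chains at weak interchain exchange.

In this paper we give such a proof, with no restriction on the doping or on the strength of the exchange. Two ingredients come from earlier work.

- The positivity we use is a form of Lieb's reflection positivity in spin space, with the associated susceptibility bound [8]. It is also familiar as the absence of a sign problem [9].
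- The idea of summing a fourth-order Ward identity over many scales and retaining a nonnegative square is from [4].

In [4] a twist in any direction acts on a local positive weight. Here only a twist in the time direction does, and we control the spatial twist by causality. The correlation inequalities of [4] are unavailable, and we replace them by an operator criterion for a spin gap.

Section II defines the model, states the theorem and proves that slow spin fluctuations are small. Section III proves the criterion and completes the proof. Section IV gives consequences and limitations. The causality estimate is proved in the Appendix.

## II. Positive Weight in the Rotating Frame

### A. Model and theorem

A chain consists of cells $x=1,\dots,L$, each with at most $d$ electron orbitals. Double occupancy may be allowed or excluded. Its Hamiltonian is

$$H_0=\sum_x V_x+\sum_x T_x,\qquad \|T_x\|\le t. \tag{1}$$

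Here $V_x$ acts in cell $x$, and $T_x$ acts on cells $x$ and $x+1$. Every term is Hermitian, conserves the electron number, and is invariant under global spin rotations and time reversal. No bound on $V_x$ is needed.

By grouping sites into cells, (1) covers Hubbard and $t$-$J$ chains, finite-range interactions, and strips of fixed width. A ring is covered by folding it.

We couple two copies $A$ and $B$, orbital by orbital:

$$H=H_0^A+H_0^B+J\sum_i \vec S_i^A\cdot\vec S_i^B,\qquad J>0. \tag{2}$$

The electron numbers $N_A$ and $N_B$ each range over the same nonempty set $\mathcal N$. A one-element set gives equal doping of the two chains, and the full set gives the grand-canonical ensemble. Let $E_0$ be the ground-state energy and put $H'=H-E_0$.

**Theorem 1.** There is $\Delta_s>0$, depending only on $t$, $J$ and $d$, such that every eigenstate of (2) with total spin $S$ has energy at least $E_0+\Delta_s S$.

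We choose the energy unit so that $J=2d$. Let $\vec M_x$ be the total spin of cell $x$ on both chains, with $\vec M_x=0$ outside the system, and put $M^\alpha(f)=\sum_x f(x)M_x^\alpha$. The tent functions at an integer scale $\ell$ are

$$f_j(x)=(1-|x/\ell-j|)_+,\qquad j\in\mathbb Z.$$

The aim of this section is the following estimate.

**Proposition 1.** For every $\epsilon>0$ there are arbitrarily large $\ell$, depending only on $\epsilon,t,d$, such that for every finite $X\subset\mathbb Z$

$$\sum_{j\in X}\vec M(f_j)^2\le \epsilon|X|+e^{\ell}H'. \tag{3}$$

Put $H_X=H-e^{-\ell}\sum_{j\in X}\vec M(f_j)^2$, and let $\langle\cdot\rangle$ be the uniform mixture of its ground states. It suffices to prove $\langle\vec M(f_j)^2\rangle\le\epsilon$ for every $j$. Indeed, then $H_X\ge\langle H_X\rangle\ge E_0-e^{-\ell}\epsilon|X|$, which is (3).

For the rest of this section and in the Appendix, $H$ stands for $H_X$, with $X$ possibly empty. Constants $C$ depend only on $t$ and $d$.

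### B. Positivity and the Ward identity

Complete the square in the exchange term. With $\vec M_i=\vec S_i^A+\vec S_i^B$, the form $d\sum_{i\in x}\vec M_i^2-\vec M_x^2$ is a sum of squares. So is $\ell\sum_x\vec M_x^2-\sum_{j\in X}\vec M(f_j)^2$. Therefore

$$H=\tilde H^A+\tilde H^B+\tfrac12\sum_x\vec M_x^2+\tfrac12\sum_kN_k^2,$$

where $\tilde H=H_0-\frac J2\sum_i\vec S_i^2$ and each $N_k$ is a real linear combination of the $M_i^\alpha$.

Apply the Trotter formula on an imaginary-time interval of length $\beta$. Write each factor $e^{-d\tau N^2/2}$ as the Gaussian average of $e^{i\sqrt{d\tau}\,\xi N}$. The latter is a spin rotation acting identically on both chains.

For fixed noise $\xi$ the evolution is thus $\mathcal K\otimes\mathcal K$. The operator $\mathcal K$ commutes with time reversal, so $\operatorname{Tr}\mathcal K$ is real. Its sign plays the role of the single-chain Berry phase. The double chain has the weight $(\operatorname{Tr}\mathcal K)^2\ge0$.

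For a field $\vec v(x,\tau)$, let $U(v)$ be the time-ordered evolution generated by $H-i\sum_x\vec v\cdot\vec M_x$. A real $v$ merely shifts the noise coupled to $\vec M_x$. For each Trotter step size we therefore have

$$\frac{\operatorname{Tr}U(v)}{\operatorname{Tr}U(0)}=\mathbb E\,e^{\varphi(v)-(v,v)/2}. \tag{4}$$

Here $\mathbb E$ is a probability expectation, $\varphi(v)$ is linear in $v$ and real for real $v$, and $(v,v')=\sum_x\int d\tau\,\vec v\cdot\vec v\,'$. We write $\|v\|$ for the $L^2$ norm.

Continue (4) to imaginary, time-independent $v$ and take absolute values. Letting $d\tau\to0$ and then $\beta\to\infty$ gives Gaussian domination:

$$H'+zM^\alpha(f)\ge-\tfrac12z^2\|f\|^2\qquad(z\in\mathbb R). \tag{5}$$

We shall also use the current $j=i[H,M^\alpha(w)]$, for profiles $w$ of width $O(\ell)$ with $\|\nabla w\|^2\ge1/(C\ell)$. We have $\|[M^\alpha(w),[M^\alpha(w),H]]\|\le C\|\nabla w\|^2$, because the term proportional to $e^{-\ell}$ is negligible. Conjugating $H'\ge0$ by $e^{izM^\alpha(w)}$ gives

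$$H'+zj\ge-Cz^2\|\nabla w\|^2. \tag{6}$$

Write $M[v]=\sum_x\int d\tau\,\vec v\cdot\vec M_x(\tau)$ and $j[q]=\int d\tau\,q(\tau)j(\tau)$. Let $G$ be the time-ordered correlation of such insertions in the state $\langle\cdot\rangle$. Assign to $M[v]$ the size $\|v\|$, and to $j[q]$ the size $\|\nabla w\|\,\|q\|$. For at most four insertions,

$$|G|\le C\times(\text{product of the sizes}). \tag{7}$$

To see this, attach a complex parameter $z_i$ to each insertion. By (5), (6) and convexity, the Hermitian part of the generator is bounded below at each time. This bounds the evolution in norm by $\exp(C\sum_i|z_i|^2\,\text{size}_i^2)$, and Cauchy's estimate gives (7).

The same proof applies to complex profiles. It also applies when any inserted operator $O$ is replaced by $O^{(s)}=e^{isH}Oe^{-isH}$ with $s$ real, since (5) and (6) are unchanged by this conjugation.

Define $W(v_1,\dots,v_k)=i^kG(M[v_1],\dots,M[v_k])$. By (4), this is the limiting expectation of the Wick product of the $\varphi(v_i)$, taken with covariance $(v,v')$. We keep the symbol $\mathbb E$ for the limiting functional. It is nonnegative on squares of real polynomials in $\varphi$, and (7) extends it to all $L^2$ fields.

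Integration by parts in $\tau$ gives the Ward identity

$$W(\hat e_\alpha w\dot q,v_1,\dots,v_k)=\sum_iW(v_1,\dots,\rho v_i,\dots,v_k)-i^kG(j[q],M[v_1],\dots,M[v_k]), \tag{8}$$

where $\rho v=wq\,\hat e_\alpha\times v$ and $\hat e_\alpha$ is the unit vector along spin axis $\alpha$. We call the last term the *defect*.

### C. A sum over scales

Fix a large $N$, and let $\ell\to\infty$ through multiples of $8^N$. Fix one tent $f=f_j$, and choose two real Schwartz functions:

- $p$, with frequencies in $1\le|\nu|\le2$ and $\int p^2=1$;
- $u\ge0$, with frequencies in $|\nu|\le1$ and $u(0)>0$.

The field to be studied is $v=\hat e_3f(x)u(\tau/\ell)/\ell$. It has $\|v\|\le C$.

For the levels $n=1,\dots,N$ put

$$\lambda_n=8^{-n}\ell,\qquad \sigma_n=Rn\lambda_n,\qquad c_n=\frac1{nZ},\qquad Z=\sum_{n=1}^N\frac1n .$$

The integer $R$ is fixed in the Appendix and depends only on $t$ and $d$.

Partition the line into intervals $I$ of length $\sigma_n$, and keep those that meet the support of $f$. Let $f_I$ be the value of $f$ at the left end of $I$. An index $a=(n,I,\tau_a)$ consists of a level, an interval and a real time.

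Let $w_a$ equal 1 within distance $4\sigma_n$ of $I$ and fall linearly to zero over a further distance $\sigma_n$. Put $p_a(\tau)=p((\tau-\tau_a)/\lambda_n)$ and

$$e_a=\hat e_1w_a\dot p_a,\qquad g_a=\hat e_2f_I1_Ip_a,\qquad b_a=\hat e_3f_I1_Ip_a^2 .$$

When (8) is applied to $e_a$, we call the rotation $\rho_a$. Then $\rho_ag_a=b_a$ and $\rho_ae_{a'}=0$. The norms satisfy

$$\|e_a\|^2\le C\sigma_n/\lambda_n,\qquad \|g_a\|^2+\|b_a\|^2\le C\sigma_n\lambda_n .$$

Let $\mu$ be the measure on indices that sums over $n$ and $I$ and integrates with $c_nu(\tau_a/\ell)\,d\tau_a/(\ell\lambda_n)$. The mass of level $n$ is at most $Cc_n\ell/(\sigma_n\lambda_n)$. Moreover,

$$\int_{\text{level }n}b_a\,d\mu=c_nv_n,\qquad \|v_n-v\|\le C\sigma_n/\ell . \tag{9}$$

This holds because $v_n$ is obtained from $v$ by replacing $f$ with its step approximation and averaging in time over a width $\lambda_n$.

The current generated by $w_a$ lies far from $g_a$, which oscillates rapidly in time. This makes the defect small.

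**Lemma 1.** Let $a$ have level $n$, and let $j=i[H,M^\alpha(w_a)]$. For $k\le2$ put

$$\mathcal D=G(j[q],M[g_a],M[v_1],\dots,M[v_k]),\qquad \mathcal B=\sigma_n^{-1/2}\|q\|\,\|g_a\|\prod_i\|v_i\| .$$

(i) If each $v_i$ either vanishes on the support of $w_a$ or has frequencies in $|\nu|\le1/(4\lambda_n)$, then $|\mathcal D|\le C\mathcal Be^{-5n}$.

(ii) If each $v_i$ vanishes for $|\tau-\tau_a|\le r\lambda_n$, with $r\ge1$, then $|\mathcal D|\le C\mathcal B(e^{-5n}+r^{-2})$.

For the profiles used below, both bounds hold up to a uniform error that decreases faster than every power of $\ell$ at fixed $N$.

The mass of $\mu$ is polynomially bounded in $\ell$, so these errors contribute $o(1)$ to what follows. We omit them until the end.

Put $P_a=\varphi(e_a)\varphi(g_a)$ and $P=\int P_a\,d\mu$. We evaluate the nonnegative quantity $\mathbb EP^2$. Wick's rule gives

$$\mathbb E P_aP_{a'}=W(e_a,g_a,e_{a'},g_{a'})+(e_a,e_{a'})W(g_a,g_{a'})+(g_a,g_{a'})W(e_a,e_{a'})+(e_a,e_{a'})(g_a,g_{a'}). \tag{10}$$

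Applying (8) to $e_a$ gives

$$W(e_a,g_a,e_{a'},g_{a'})=W(b_a,e_{a'},g_{a'})+T_{aa'}+\text{defect}, \tag{11}$$

where $T_{aa'}=W(g_a,e_{a'},\rho_ag_{a'})$.

**Equal levels.** Abbreviate $\sigma_n,\lambda_n$ to $\sigma,\lambda$. Let $\delta_{aa'}=(1+|\tau_a-\tau_{a'}|/\lambda)^{-2}$ if the supports of $w_a$ and $w_{a'}$ meet, and let $\delta_{aa'}=0$ otherwise. Apply (8) once more:

$$W(b_a,e_{a'},g_{a'})=W(b_a,b_{a'})+W(\rho_{a'}b_a,g_{a'})+\text{defect}.$$

By (7) and the decay of $p$, each of the following is at most $C\sigma^2\delta_{aa'}$: the contractions in (10), the term $T_{aa'}$, and $W(\rho_{a'}b_a,g_{a'})$.

The two defects are at most $C\sigma^2(\delta_{aa'}+e^{-5n})$. If the supports are disjoint, this is Lemma 1(i). Otherwise put $r=|\tau_a-\tau_{a'}|/(2\lambda)$. For $r<1$ use (7). For $r\ge1$, split each $v_i$ at time distance $r\lambda$ from the center of the current insertion. The near part has relative norm at most $Cr^{-2}$ and is bounded by (7). The far parts are covered by Lemma 1(ii). Hence

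$$|\mathbb EP_aP_{a'}-W(b_a,b_{a'})|\le C\sigma^2(\delta_{aa'}+e^{-5n}).$$

We have $\int\delta_{aa'}\,d\mu(a')\le Cc_n/\ell$ and $|W(v_n,v_n)|\le C$. Level $n$ therefore contributes at most

$$Cc_n^2(1+\sigma_n/\lambda_n+64^ne^{-5n})\le Cnc_n^2$$

in absolute value. The sum over $n$ is $O(1/Z)$.

**Unequal levels.** Let $a$ have level $n$ and $a'$ level $n'<n$. Write $\sigma,\lambda$ and $\sigma',\lambda'$ for their scales. The contractions in (10) vanish, because the frequency bands are disjoint.

The defect in (11) is at most $C\lambda\sigma'e^{-5n}$, by Lemma 1(i). Its integral over both indices is at most $Cc_nc_{n'}64^ne^{-5n}$.

To estimate $T_{aa'}$, put $\theta=(1+|\tau_a-\tau_{a'}|/\lambda')^{-2}$. For fixed $I$, the $\mu$-integral of $\theta$ over $\tau_a$ is at most $Cc_n\lambda'/(\ell\lambda)$. The term $T_{aa'}$ vanishes unless the support of $w_a$ meets $I'$. There are two cases.

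*(a) The support of $w_a$ is not contained in $I'$.* There are boundedly many such $I$ for each $a'$. By (7),

$$|T_{aa'}|\le C\sigma\lambda\theta(\sigma'/\lambda')^{1/2}.$$

The integral over both indices is at most $Cc_nc_{n'}\sigma/\lambda'$.

*(b) The support of $w_a$ is contained in $I'$.* Then $\rho_ag_{a'}=f_{I'}\hat e_3w_a\dot q$ with $\dot q=p_ap_{a'}$. This product has frequencies in $3/4\le\lambda|\nu|\le9/4$. So $q$ can be taken to be its convolution with a Schwartz kernel of width $\lambda$, and

$$|q(\tau)|\le C\lambda\theta\,(1+|\tau-\tau_a|/\lambda)^{-2}.$$

Apply (8) to this field, and call the rotation $\tilde\rho$:

$$T_{aa'}=f_{I'}\left[W(\tilde\rho g_a,e_{a'})+W(g_a,\tilde\rho e_{a'})\right]+\text{defect}.$$

By Lemma 1(i), the defect is again at most $C\lambda\sigma'e^{-5n}$.

The second term is at most $C\sigma\lambda^2\theta/\lambda'$, and there are at most $\sigma'/\sigma$ intervals $I$. Its integral over $a$ is at most $Cc_n\lambda\sigma'/\ell$.

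In the first term we integrate over $a$ before using (7). The resulting field is supported in $I'$ and is bounded by $C(c_n\lambda/\ell)(1+|\tau-\tau_{a'}|/\lambda')^{-2}$. This again gives $Cc_n\lambda\sigma'/\ell$. After integration over $a'$, both terms are at most $Cc_nc_{n'}\lambda/\lambda'$.

It remains to treat the first term of (11). Its integral over $a$ is $c_nW(v_n,e_{a'},g_{a'})$. By (7) and (9), replacing $v_n$ by $v$ changes the full integral by at most $Cc_nc_{n'}\sigma/\lambda'$. Next,

$$W(v,e_{a'},g_{a'})=W(v,b_{a'})+W(\rho_{a'}v,g_{a'})+\text{defect}. \tag{12}$$

By Lemma 1(i), this defect is at most $C\lambda'e^{-5n'}$.

The field $\rho_{a'}v$ has the form $\hat e_2(w_{a'}f)\dot q$ with $\|q\|\le C\lambda'^{3/2}/\ell$. It is parallel to $g_{a'}$, so (8) leaves only a current insertion. Since $\|\nabla(w_{a'}f)\|^2\le C/\sigma'$, the bound (7) gives $|W(\rho_{a'}v,g_{a'})|\le C\lambda'^2/\ell$.

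Using (9), the integral of (12) over level $n'$ is

$$c_{n'}\left[W(v,v)+O(\sigma'/\ell+\lambda'/\sigma'+8^{n'}e^{-5n'})\right]=c_{n'}\left[W(v,v)+O(1/n')\right].$$

**Summation.** We have $c_n\sigma_n/\lambda_{n'}=(R/Z)8^{n'-n}$, $\sum_nc_n=1$ and $\sum_nc_n/n\le C/Z$. Every error above therefore sums to $O(1/Z)$. Also $2\sum_{n>n'}c_nc_{n'}=1+O(Z^{-2})$. Thus

$$0\le\mathbb EP^2=W(v,v)+O(1/Z)+o(1). \tag{13}$$

Let $\varrho(d\omega)$ be the spectral measure of $M^3(f)$ in the state $\langle\cdot\rangle$. Its total mass is $k=\langle M^3(f)^2\rangle$. Then

$$-W(v,v)=\int\varrho(d\omega)\iint u(s)u(s')e^{-\omega\ell|s-s'|}\,ds\,ds'\ge\frac1C\int\frac{\varrho(d\omega)}{1+\omega\ell}.$$

The double-commutator sum rule gives $\int\omega\ell\,\varrho(d\omega)\le C$. By (13) and the Schwarz inequality,

$$k^2\le C\,(Z^{-1}+o(1))\,(k+C).$$

Since $Z\ge\log N$, we can make $3k\le\epsilon$ by taking first $N$ and then $\ell$ large. By rotation invariance $3k=\langle\vec M(f)^2\rangle$. All bounds are uniform in $L$, $X$ and $j$. This proves Proposition 1. ∎

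## III. From Small Fluctuations to the Spin Gap

We return to the Hamiltonian (2). Subsections A and B use only its SU(2) invariance and its nearest-cell structure, and the constants $C$ in them are numerical.

Decompose the term that joins cells $x$ and $x+1$ as $\sum_\mu h_x^\mu$, where $h_x^\mu$ transfers an amount $\mu$ of $M^3$ from $x$ to $x+1$. Choose $K$ with $\sum_\mu\mu^2\|h_x^\mu\|\le K$ for all $x$. For (2), $K$ and the range of $\mu$ depend only on $t$ and $d$.

At scale $\ell$ write $m_j^\alpha=M^\alpha(f_j)$ and $m_j=m_j^3$. We say that $\mathsf P(\ell,\Delta,\kappa)$ holds if

$$\sum_{j\in X}m_j\le H'/\Delta+\kappa|X|\qquad\text{for every finite }X\subset\mathbb Z. \tag{14}$$

By symmetry, (14) then holds for every spin axis and for both signs.

**Theorem 2.** There is a universal $c_0>0$ with the following property. If $\mathsf P(\ell,\Delta,\kappa)$ holds with $0<\kappa\le c_0$ and $K\kappa\le c_0\ell\Delta$, then $H'\ge\frac12\Delta\sum_xM_x^3$.

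The ratio $\kappa/(\ell\Delta)$ is a spin susceptibility at scale $\ell$. The theorem says that a sufficiently small susceptibility at one scale implies a spin gap.

### A. Quantization and localization of the spin

Define the ramps $r_j=\sum_{i\ge j}f_i$, which rise from 0 to 1 on $[(j-1)\ell,j\ell]$. Put

$$y_j=M^3(r_j),\qquad Q_j=\sum_{\alpha=1,3}\ \sum_{i=j-2}^{j}\min\{(m_i^\alpha)^2,1\}.$$

The twist operator of Lieb, Schultz and Mattis [10], taken with angle $4\pi$, is a commutator of local rotations. As a result $y_j$ stays near a multiple of $1/2$ when the local fluctuations are small.

**Lemma 2.** In every state,

$$|\langle e^{4\pi iy_j}\rangle-1|\le C\langle Q_j\rangle,\qquad |\langle e^{4\pi i(y_j-y_k)}\rangle-1|\le C\langle Q_j+Q_k\rangle .$$

*Proof.* Put $U=e^{i\pi(m^1_{j-1}+m^1_j)}$ and $V=e^{2\pi i(m^3_{j-2}+m^3_{j-1})}$. We claim that

$$UVU^{-1}V^{-1}=e^{4\pi iy_j}.$$

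It suffices to check this in SU(2) at each $x$.

- For $x\le(j-2)\ell$, $U=1$, and both sides are 1.
- For $(j-2)\ell\le x\le(j-1)\ell$, $V=-1$, and both sides are 1.
- For $(j-1)\ell\le x\le j\ell$, $U=i\sigma^1$ and $V=e^{i\pi(1-r_j)\sigma^3}$. The commutator is $V^{-2}=e^{2\pi ir_j\sigma^3}$.
- For $x\ge j\ell$, $V=1$, and both sides are 1.

For unitaries $U_i$ and a unit vector $\psi$, put $d_i=\|(U_i-1)\psi\|$. Induction on the number of factors gives

$$\Big|\langle U_1\cdots U_r\rangle-1-\sum_i(\langle U_i\rangle-1)\Big|\le\sum_{i<k}d_id_k .$$

In our products the factors occur in inverse pairs, and $\langle U_i\rangle+\langle U_i^{-1}\rangle-2=-d_i^2$. Finally, $d_i^2\le C\langle Q_j\rangle$ for $U$, $V$ and their inverses. ∎

We also need an elementary inequality. For real $m$ and $0<\eta\le1$,

$$m\le(1+\eta)\,m\,1_{m\ge1/8}+\frac{\sin4\pi m}{4\pi}+\frac{1-\cos4\pi m}{\eta}. \tag{15}$$

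To prove it, let $z$ be the distance from $m$ to $\mathbb Z/2$. Then $1-\cos4\pi m\ge32z^2$ and $|\sin4\pi m|\le4\pi z$.

- For $m\ge1/8$, use $\eta/8-z+32z^2/\eta\ge0$.
- For $0\le m<1/8$, use $m-\sin(4\pi m)/4\pi\le4m^2$.
- For $m<0$, use $m\le\sin(4\pi m)/4\pi$.

The next lemma is a version of the IMS localization formula [11]. It lets us apply a field only where spin is actually found. Given $m_*>0$, let $\vartheta(m)$ be 0 for $m\le m_*$, $\pi/2$ for $m\ge2m_*$, and linear in between.

**Lemma 3.** Let $F_k$ and $B_k$ be finitely many real functions of the commuting operators $M_x^3$. Suppose that $\sum_{k\in T}B_k\le H'/\Delta$ for every index set $T$. Then

$$\sum_kB_k\sin^2\vartheta(F_k)\le(H'+\mathcal E)/\Delta,\qquad \mathcal E=\sum_{x,\mu}h_x^\mu\Gamma_x^\mu . \tag{16}$$

Here $\Gamma_x^\mu$ is a function of the $M^3$'s satisfying

$$|\Gamma_x^\mu|\le\frac{\pi^2}{8m_*^2}\sum_k(\delta_x^\mu F_k)^2,$$

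and $\delta_x^\mu F_k$ is the change in $F_k$ caused by $h_x^\mu$.

*Proof.* Put $A_T=\prod_{k\in T}\sin\vartheta(F_k)\prod_{k\notin T}\cos\vartheta(F_k)$, so that $\sum_TA_T^2=1$. Multiply the hypothesis for $T$ by $A_T$ on both sides, and sum over $T$. The terms of $H$ inside a cell commute with $A_T$. The remaining terms give (16), with

$$\Gamma_x^\mu=\prod_k\cos[\vartheta(F_k+\delta_x^\mu F_k)-\vartheta(F_k)]-1 .$$

The bound follows from $|\prod\cos\theta_k-1|\le\frac12\sum\theta_k^2$. ∎

For $F_k=M^3(\phi_k)$, the lemma gives $\|\mathcal E\|\le CKm_*^{-2}\sum_k\|\nabla\phi_k\|^2$. A sum of consecutive tents has $\|\nabla\phi\|^2=2/\ell$.

### B. Proof of the criterion

Tents at scale $\Lambda\ell$, with $\Lambda$ an integer, are averages of sums of $\Lambda$ consecutive tents at scale $\ell$. If $m_k'$ denotes the operator at the larger scale, then

$$m_k'=\frac1\Lambda\sum_{s=0}^{\Lambda-1}m_{k,s},\qquad m_{k,s}=\sum_{j=\Lambda k-s}^{\Lambda k-s+\Lambda-1}m_j=y_{\Lambda k-s}-y_{\Lambda k-s+\Lambda}. \tag{17}$$

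For fixed $s$ the index intervals are disjoint. Hence $\mathsf P(\ell,\Delta,\kappa)$ implies $\mathsf P(\Lambda\ell,\Delta,\Lambda\kappa)$. We now improve on this.

Suppose that $\mathsf P(\ell,\Delta,\kappa)$ holds with

$$\kappa=\eta^4,\qquad \zeta:=\frac K{\ell\Delta}\le\eta^{16}, \tag{18}$$

where $\eta$ is a small negative power of 2. Apply Lemma 3 with $F_j=m_j$, $B_j=m_j-\kappa$ and $m_*=2\kappa$. Since $\zeta\le\kappa^4$, we obtain

$$\sum_{j\in X}(m_j-4\kappa)_+\le2H'/\Delta+C\kappa^2|X|. \tag{19}$$

The factor 2 is not needed here, but will be convenient later. Now $\min(m^2,1)\le64\kappa^2+2(|m|-4\kappa)_+$. So (19), used for both signs and both axes, implies

$$\sum_{j\in X}Q_j\le C(H'/\Delta+\kappa^2|X|). \tag{20}$$

Take $\Lambda=\eta^{-2}$, so that $\Lambda\kappa=\eta^2$. For fixed $s$, apply Lemma 3 with $F_k=m_{k,s}$, $B_k=m_{k,s}-\Lambda\kappa$ and $m_*=1/16$:

$$(1-8\eta^2)\sum_{k\in X}m_{k,s}1_{m_{k,s}\ge1/8}\le H'/\Delta+C\zeta|X|.$$

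Combining this with (15) and Lemma 2 gives

$$\sum_{k\in X}m_{k,s}\le(1+C\eta)\frac{H'}\Delta+C\zeta|X|+\frac C\eta\sum_{k\in X}(Q_{\Lambda k-s}+Q_{\Lambda k-s+\Lambda}).$$

Average over $s$. The indices $\Lambda k-s$ are all distinct. By (20), the last sum therefore averages to at most $C[H'/(\Lambda\Delta)+\kappa^2|X|]$. Thus

$$\sum_{k\in X}m_k'\le(1+C\eta)H'/\Delta+C\eta^7|X|.$$

For small $\eta$, this says that $\mathsf P(\Lambda\ell,\Delta/(1+C\eta),(\eta/2)^4)$ holds. The new value of $\zeta$ is $(1+C\eta)\eta^2\zeta\le(\eta/2)^{16}$. So (18) is reproduced with $\eta/2$ in place of $\eta$, and the step can be repeated indefinitely.

Fix a universal starting value $\eta_0$ small enough that $\prod_{k\ge0}(1+C2^{-k}\eta_0)\le2$. Then $\Delta$ never falls below half its initial value, while $\kappa\to0$ and $\ell\to\infty$. Once $\ell\ge L$, we have $m_0+m_1=\sum_xM_x^3$. The conclusion of Theorem 2 follows from (14).

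To start the iteration, take $c_0=\eta_0^{20}/2$. Pass to the scale $\Lambda\ell$ with $\Lambda=\lfloor\eta_0^4/\kappa\rfloor$. Then $\Lambda\kappa\le\eta_0^4$ and $K/(\Lambda\ell\Delta)\le\eta_0^{16}$, which gives (18). ∎

### C. Proof of Theorem 1

Gaussian domination alone satisfies the criterion only when $J$ is large compared with $t$. We use Proposition 1 to reduce the cost of the localization in Lemma 3.

Fix small $\kappa$ and $\epsilon$, and take $\ell$ from Proposition 1. Let $y_i$ be the ramp operators at this scale, and put $\beta_i=1-\cos4\pi y_i$. Lemma 2 and (3) give, for every finite $Y$,

$$\sum_{i\in Y}\beta_i\le C(\epsilon|Y|+e^\ell H'). \tag{21}$$

Let $m_j$ and $Q_j$ now refer to a much larger scale $\Lambda\ell$, and put $\Delta=\kappa/(\Lambda\ell)$. A sum of $|X|$ tents at this scale has squared norm at most $\Lambda\ell|X|$. So (5) gives $\mathsf P(\Lambda\ell,\Delta,\kappa)$.

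We can write $m_j=\sum_iD_{ji}y_i$, where $D_{ji}=\pm1/\Lambda$ on the $2\Lambda$ small ramps under the $j$th tent, and $D_{ji}=0$ elsewhere. Define

$$\tilde m_j=\sum_iD_{ji}\Phi(y_i),\qquad \Phi(y)=y-\frac{\sin4\pi y}{4\pi}.$$

The derivative of $\Phi$ at $y_i$ is $\beta_i$, which is usually small. Thus $\tilde m_j$ hardly changes when spin crosses a bond.

Given $X$, let $Y$ be the set of small ramps involved, so that $|Y|\le2\Lambda|X|$. Apply Lemma 3 with $F_j=\tilde m_j$, $B_j=m_j-\kappa$ and $m_*=2\kappa$. We have

$$(m-\kappa)\sin^2\vartheta(\tilde m)\ge(m-4\kappa)_+-2|m-\tilde m|,$$

and therefore

$$\sum_{j\in X}(m_j-4\kappa)_+\le\frac{H'+\mathcal E}{\Delta}+2\sum_{j\in X}|m_j-\tilde m_j|. \tag{22}$$

Since $|\sin4\pi y_i|\le\sqrt\epsilon+\beta_i/\sqrt\epsilon$, the last sum is at most $C\Lambda^{-1}\sum_{i\in Y}(\sqrt\epsilon+\beta_i/\sqrt\epsilon)$.

To bound $\mathcal E$, take a bond $x$ in the $i$th small ramp. The operator $h_x^\mu$ shifts $y_i$ by $\mu/\ell$ and leaves the other $y$'s unchanged. At most two values of $j$ have $D_{ji}\ne0$. Hence

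$$|\Gamma_x^\mu|\le\frac{C(\beta_i+1/\ell)^2}{\kappa^2\Lambda^2\ell^2}.$$

The shift changes $\beta_i+1/\ell$ by at most a constant factor. We may therefore move one power of $\beta_i+1/\ell$ to the left of $h_x^\mu$ and apply the Schwarz inequality. Summing over the $\ell$ bonds of each ramp, and using $\beta_i\le2$, gives

$$\frac{\mathcal E}\Delta\le\frac C{\kappa^3\Lambda}\sum_{i\in Y}(\beta_i+1/\ell).$$

By (21), the right side of (22) is at most

$$\frac{H'}\Delta+\frac C{\kappa^3}\Big(\sqrt\epsilon+\frac1\ell\Big)|X|+\frac{Ce^\ell}{\kappa^3\sqrt\epsilon\,\Lambda}H'.$$

For the given $\kappa$, choose $\epsilon$ small, then $\ell$ large, and then $\Lambda$ large. The expression above is then at most $2H'/\Delta+\kappa^2|X|$. This establishes (19), and hence (20), at the scale $\Lambda\ell$.

Finally, apply (15) with $\eta=1$ and Lemma 2 at that scale. For $\kappa\le1/64$,

$$m_j\le4(m_j-4\kappa)_++C(Q_j+Q_{j+1}).$$

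Summing over $j\in X$ gives $\mathsf P(\Lambda\ell,\Delta/C_1,C_1\kappa^2)$, with a numerical constant $C_1$.

The hypotheses of Theorem 2 now read $C_1\kappa^2\le c_0$ and $C_1^2K\kappa\le c_0$. Both hold if $\kappa$ was chosen small enough at the outset. Therefore

$$H'\ge\frac{\Delta}{2C_1}\sum_xM_x^3 .$$

Every choice depended only on $t/J$ and $d$. Evaluating this inequality on the highest-weight state of a multiplet proves Theorem 1. ∎

## IV. Discussion

Theorem 1 establishes the spin gap predicted in [1] for antiferromagnetic exchange without interchain hopping. It also shows that the condition on the doping proposed there is unnecessary in this case. The lower bound is the same for every filling and every Hubbard $U$, and for any disorder shared by the two chains. There are three immediate consequences.

**(1) Electrons bind in pairs at every filling.** Let $E(n_A,n_B)$ be the lowest energy at given electron numbers. Take $\mathcal N=\{n,n+1\}$, and add a chemical potential to $V_x$ so that $E(n,n)=E(n+1,n+1)$. This does not change $\Delta_s$. Ground states are singlets, while states with an odd electron number have $S\ge1/2$. Hence

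$$E(n+1,n)+E(n,n+1)-E(n,n)-E(n+1,n+1)\ge\Delta_s .$$

The left side does not depend on the chemical potential. The binding holds for arbitrarily strong repulsion.

**(2) Correlations that carry spin decay exponentially.** Consider a local operator of nonzero spin that acts within the chosen Hilbert space. This operator and its adjoint map a ground state to states of energy at least $E_0+\Delta_s/2$. That is the only spectral information used in the clustering argument of Hastings and Koma [12]. Spin correlations therefore decay exponentially. In the grand-canonical ensemble, so do the electron Green function and the triplet pair correlations.

**(3) The doped system remains gapless in the singlet sector.** Take a translation-invariant single-orbital ring with $0<n<L$ electrons per chain. A singlet ground state has $n$ up-spin electrons in total. The theorem of Yamanaka, Oshikawa and Affleck [13] then gives an excitation of energy $O(1/L)$ at momentum transfer $2\pi n/L=4k_F$. By Theorem 1 it is a singlet for large $L$. This is the wavenumber assigned in [1] to the bipolaron density wave.

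The proof has clear limits. Its bound on $\Delta_s$ is extremely small at weak exchange and is not an estimate of the true gap. The positivity requires identical chains, antiferromagnetic exchange and no interchain hopping. We do not treat ferromagnetic exchange or unequal fixed dopings. Nor do we prove the relation of [1] between the superconducting and density-wave exponents.

Theorem 2 needs none of these positivity assumptions. It reduces the spin gap of any short-range SU(2)-invariant chain or ladder to a bound on its magnetic response at one length scale.

## Appendix: Causality Bound on the Defect

We prove Lemma 1, writing $\sigma=\sigma_n$ and $\lambda=\lambda_n$.

We use the Lieb–Robinson bound in the form that is independent of on-site terms [14]. For even operators $O$ and $O'$ whose supports are a distance $D$ apart, it states that

$$\|[O^{(s)},O']\|\le C\,|\operatorname{supp}O|\,\|O\|\,\|O'\|\,e^{-c(D-v_0|s|)} .$$

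For the Hamiltonian (2), the constants $C$, $c$ and $v_0$ depend only on $t$.

Fix an integer $R\ge20v_0$ and put $s_0=\sigma/(2v_0)$, so that $s_0/\lambda\ge10n$. At fixed $N$, $\sigma$ is proportional to $\ell$. For $D\ge\sigma-1$ and $|s|\le s_0$, the commutator is thus exponentially small in $\ell$.

By Duhamel's formula, the extra term in $H_X$ changes the relevant evolved operators, and the current $j$, by at most $e^{-\ell}$ times a power of $\ell$. The norms of the other inserted operators and the integrals of their profiles are polynomially bounded. All commutators between separated operators below therefore fall within the error allowed in Lemma 1.

Split $p=p_++p_-$ into its positive- and negative-frequency parts. We treat $p_+$, and $p_-$ is treated by reversing the sign of $s$. For $s\ge0$,

$$\|p_+(\cdot+is)\|\le e^{-s}\|p_+\|,\qquad |p_+(\tau+is)|\le Ce^{-s/2}(1+|\tau|)^{-3}. \tag{A1}$$

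**Part (i).** Divide space into five regions: the interval $I$, three successive shells of width $\sigma$ around it, and the exterior. The current lies in the exterior.

Split each $v_i$ according to these regions. This produces at most 25 terms. In each term, at least one shell contains no piece of any $v_i$, because $k\le2$. Call the insertions inside that shell the *inner group*. The group contains $g_a$, and its other members have frequencies in $|\nu|\le1/(4\lambda)$.

Replace every operator $O$ of the inner group by $O^{(s)}$, and its time profile $\phi(\tau)$ by $\phi(\tau+is)$. We claim that the correlation does not depend on $s$ for $0\le s\le s_0$.

Indeed, $\partial_sO^{(s)}=i[H,O^{(s)}]$. Acting on the time-ordered function, $\partial_s$ therefore equals $i$ times the sum of the time derivatives of the inner group, apart from contact terms. Contact terms within the group cancel in pairs. Those between the group and the other insertions are commutators across the empty shell, and are negligible. Integration by parts then cancels the derivative of the profiles, which proves the claim.

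At $s=s_0$, the norm of $g_a$ has gained a factor $e^{-s_0/\lambda}$, by (A1). Each of the at most two other inner profiles has grown by at most $e^{s_0/(4\lambda)}$. The bound (7), which holds for the evolved operators, gives

$$|\mathcal D|\le C\mathcal Be^{-s_0/(2\lambda)}\le C\mathcal Be^{-5n}.$$

**Part (ii).** Choose a smooth cutoff $\chi(\tau)$ that equals 1 for $|\tau-\tau_a|\le r\lambda/2$, vanishes for $|\tau-\tau_a|\ge r\lambda$, and satisfies $|\dot\chi|\le C/(r\lambda)$. The part $(1-\chi)g_a$ has relative norm at most $Cr^{-2}$, and (7) bounds its contribution.

In the remaining part we shift only $g_a$. Let $O=M^2(f_I1_I)$, and let $\phi(\tau)=p_+((\tau-\tau_a)/\lambda)$. There are no contact terms with the $v_i$, since they vanish on the support of $\chi$. The contact term with the current is negligible by causality. The same integration by parts now gives, inside $G$,

$$O[\chi\phi]=O^{(s_0)}[\chi\,\phi(\cdot+is_0)]+i\int_0^{s_0}ds\;O^{(s)}[\dot\chi\,\phi(\cdot+is)].$$

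By (A1), the first term has relative size at most $Ce^{-s_0/\lambda}$. The second has relative size at most

$$\frac C{r\lambda}\,r^{-2}\int_0^\infty e^{-s/(2\lambda)}ds\le Cr^{-2}.$$

The bound (7) completes the proof. ∎
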